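\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainA}{Theorem \ref{main}}
\newtheorem*{mainB}{Theorem \ref{sumrule}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CPb}{\overline{\mathbb{CP}^2}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\SW}{\mathrm{SW}}
\newcommand{\s}{\mathfrak s}

\begin{document}
\title{Whitehead doubles of positive knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that both untwisted Whitehead doubles of every nontrivial positive knot have infinite order in the smooth concordance group. The new case is the negative clasp. The proof glues the four-fold branched cover of a slice disk into a blown-up elliptic surface, and obtains a parity contradiction from a sum rule for Seiberg--Witten invariants.
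\end{abstract}
\maketitle

\section{Introduction}

The untwisted Whitehead doubles $\Wh^{\pm}(J)$ of a knot $J$ have trivial Alexander polynomial, so they are topologically slice \cite{FQ}. Problem 1.38 in Kirby's list \cite{Kirby} asks whether they can be smoothly slice when $J$ is not. The known results depend on the sign of the clasp. If $J$ is a nontrivial positive knot, then $\Wh^+(J)$ is not slice \cite{CoG,Ru}. In fact it has $\tau=1$ by Hedden's formula \cite{He}, and hence infinite order.

The knot $\Wh^-(J)$ is harder to detect. By undoing either the clasp or the companion, one finds null-homologous disks for it in definite manifolds of both signs, so $\tau$ and similar invariants vanish. Knots with two non-slice doubles were found by Dai, Hedden, Mallick and Stoffregen \cite{DHMS} and by Lewark and Zibrowius \cite{LZ}, but their results do not apply to positive companions. Even the negative double of the right-handed trefoil is recorded as an open case in \cite{KS}.

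In this paper, we settle the problem for all positive knots, and we also rule out finite order. Let $T$ be the right-handed trefoil. Write $J\ge T$ if $J$ is concordant to a knot that can be turned into $T$ by changing positive crossings to negative ones.

\begin{theorem}\label{main}
Let $J_1,\dots,J_m\ge T$, with $m\ge1$. Then $\Wh^-(J_1)\#\cdots\#\Wh^-(J_m)$ is not smoothly slice in any $\Z/2$-homology ball.
\end{theorem}

Every nontrivial positive knot satisfies $J\ge T$ \cite{CoG,PT}. Together with Hedden's formula and mirroring, this gives the following.

\begin{corollary}
If $J$ is a nontrivial positive or negative knot, then $\Wh^+(J)$ and $\Wh^-(J)$ both have infinite order in the smooth concordance group. In particular, this holds for every nontrivial torus knot.
\end{corollary}

The obstruction comes from the geography of closed $4$-manifolds. For such a manifold $X$, put $\chi_h=(\chi+\sigma)/4$ and $c(X)=\chi_h-(2\chi+3\sigma)$. Mari\~no, Moore and Peradze \cite{MMP} predicted that the Seiberg--Witten series of $X$ vanishes to order $c(X)-2$. We use the following mod $2$ form of their prediction. Here $K_\s$ is the rational first Chern class of a spin$^c$ structure $\s$.

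\begin{theorem}\label{sumrule}
Let $X$ be a closed $4$-manifold of Seiberg--Witten simple type, with $|H_1(X;\Z)|$ odd, $b^+\ge3$ odd and $c(X)\ge3$. Suppose that $\Lambda\in H^2(X;\Z)$ is orthogonal to all basic classes, that $\Lambda^2=4-4\chi_h$, and that $\Lambda\cdot\Delta+\Delta^2$ is odd for some embedded sphere $\Delta$. If $p$ is a rational polynomial on $H^2(X;\Q)$ of degree at most $c(X)-3$ with integer values on the basic classes, then
$$\sum_\s \SW(\s)\,p(K_\s)\equiv0\pmod 2.$$
\end{theorem}

The mechanism behind Theorem \ref{sumrule} is due to Feehan, Kronheimer, Leness and Mrowka \cite{FKLM}, and uses the $SO(3)$ monopoles of Pidstrigach--Tyurin and Feehan--Leness \cite{FL1,FL2}. Their theorem assumes a conjecture on lower-level reducibles \cite[Conjecture 3.1]{FKLM}, and the later result \cite{FL3} assumes a gluing hypothesis. We therefore include a proof, in which a homological argument replaces these assumptions. Nonabelian monopoles have recently also been applied to the simple type conjecture \cite{ST}; we do not use that work.

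To prove Theorem \ref{main}, we show that the four-fold branched cover of the knot bounds a negative-definite handlebody $W$ inside a blown-up elliptic surface. The branched cover of a slice disk could be substituted for $W$, much as in a rational blowdown. Floer homology then shows that a certain Seiberg--Witten invariant of the new manifold is odd, while Theorem \ref{sumrule} shows that it is even. Both steps use the deck transformation.

\medskip
{\bf Organization of the paper.} In Section \ref{sec:sum}, we prove Theorem \ref{sumrule}. In Section \ref{sec:handles}, we construct $W$ and compute one Floer group. In Section \ref{sec:basic}, we build the closed manifold and constrain its basic classes. In Section \ref{sec:proof}, we prove Theorem \ref{main}.

{\bf Conventions.} Manifolds are smooth and oriented. We identify $H_2$ and $H^2$ of a closed $4$-manifold. Floer homology has coefficients in $\Z/2$. We write $X_0(T)$ for the zero trace of $T$, which is the neighborhood of a cusp fiber.

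\section{The sum rule}\label{sec:sum}

In this section, $X$ and $\Lambda$ are as in Theorem \ref{sumrule}, and $\delta=c(X)-3$. We may assume that $X$ has a basic class.

\subsection{$SO(3)$ monopoles}
Choose spinor bundles $\mathbb S^\pm$ and a $U(2)$ bundle $E$ with
$$c_1(\mathbb S^+)+c_1(E)=\Lambda,\qquad p_1(\mathfrak{su}(E))=\Lambda^2+2\chi+3\sigma .$$
For instance, take a basic spin$^c$ structure and let $E$ be the sum of a trivial and a suitable line bundle. Let $E_\ell$ have the same determinant as $E$ and $c_2(E_\ell)=c_2(E)-\ell$. We call $\ell\geq 0$ the \emph{level}.

We consider pairs $(A,\Phi)$ of class $L^q_1$, with $q>4$. Here $A$ is a connection on $E_\ell$ with fixed determinant and $\Phi$ is a section of $\mathbb S^+\otimes E_\ell$. We divide by the unitary automorphisms of constant determinant. The equations of \cite{FL1} are
\begin{equation}\label{eq}
(F_A^+)_0=(\Phi\Phi^*)_{00},\qquad D_A\Phi=0.
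\end{equation}
The instanton moduli space on $E_\ell$ has dimension $-2p_1-6\chi_h=2\delta-2-8\ell$. The complex index of $D_A$ is $(p_1+\Lambda^2-\sigma)/4=2+\ell$. Thus \eqref{eq} has expected dimension $2\delta+1-6\ell$.

Call a pair with $\Phi\ne0$ \emph{abelian} if $\Phi$ lies in $\mathbb S^+\otimes L$ for a parallel line subbundle $L$, and \emph{free} otherwise. Free pairs have trivial stabilizer. Abelian solutions are Seiberg--Witten monopoles for $\s=\mathbb S\otimes L$, at the level given by $p_1(\mathfrak{su}(E_\ell))=(K_\s-\Lambda)^2$. By our hypotheses, every basic class occurs at level zero.

Solutions with $\Phi=0$ are instantons. None is flat, because $w_2(\mathfrak{su}(E))$ is nonzero on $\Delta$. Fix a generic metric. Since $b^+>0$ and $H^1(X;\Z/2)=0$, all instantons are then regular, and irreducible on every open set \cite{DK,KM95}.

\subsection{Perturbations}
We need perturbations that are continuous under bubbling. Let $R_A=(1+\nabla_A^*\nabla_A)^{-1}$, acting on sections of $E_\ell$. Start with the contractions of $\Phi$ against smooth sections of $\mathbb S^+$. Close this collection under sums, multiplication by smooth functions, and $R_A$. For $t$ in the resulting collection, we call $s=R_A^2t$ a \emph{probe}. It is an equivariant function of $(A,\Phi)$, linear in $\Phi$, and defined at all levels.

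\begin{lemma}\label{probe}
\begin{enumerate}
\item Each probe satisfies $\|s\|_\infty\le C\|\Phi\|_2$, with $C$ independent of $A$.
\item Suppose $(A_i,\Phi_i)\to(A,\Phi)$ weakly in $L^q_{1,\mathrm{loc}}$ away from a finite set, with $\|\Phi_i\|_\infty$ bounded. Then each probe converges in $L^q(X)$.
\item At every point of $X$, the probes span the smallest parallel subbundle containing $\Phi$.
\end{enumerate}
\end{lemma}
\begin{proof}
Kato's inequality gives $|R_At|\le R|t|$, where $R$ is the scalar resolvent. Since $R^2$ maps $L^2$ to $L^\infty$, we get (1).

For (2), suppose that the $t_i$ are uniformly bounded and converge to $t$ away from the finite set. Then $R_{A_i}t_i$ is bounded in $L^\infty$ and in energy. Any limit solves $(1+\nabla_A^*\nabla_A)s=t$ away from the finite set, and equals $R_At$ because points have zero capacity. Induction and bounded convergence give (2).

For (3), let $\Pi$ be the $L^2$ projection onto the closed span of the collection. It commutes with multiplication by functions, so it is a bundle endomorphism. It also commutes with $R_A$, hence with $\nabla_A^*\nabla_A$, and this forces $\nabla_A\Pi=0$. Thus $\Pi$ is the projection onto the stated subbundle. Applying $R_A^2$ gives a $C^0$-dense set of its sections.
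\end{proof}

We add to the right side of \eqref{eq} terms of the form
\begin{equation}\label{pert}
(1+\|\Phi\|_2^2)^{-3}\big(\omega\otimes(s_1s_2^*)_0,\ \psi\otimes s_3\big).
\end{equation}
Here $\omega$ is a smooth self-dual form, $\psi$ is a smooth section of $\mathbb S^-$, the $s_i$ are probes, and $(\cdot)_0$ is projection to $\mathfrak{su}(E_\ell)$. We also allow such a term to be multiplied by $\int|s_4\wedge s_5|^2$. Form a Banach space $\mathcal P$ of rapidly convergent sums from a countable dense family of these terms. Let $\mathcal P_0$ be the subspace built from terms with the extra factor.

All these perturbations vanish when $\Phi=0$ and preserve the abelian locus. Those in $\mathcal P_0$ vanish on that locus. By Lemma \ref{probe}(3), the values of $\mathcal P_0$ at a free pair are dense in the target of \eqref{eq}. The values of $\mathcal P$ at an abelian pair are dense in the abelian part of the target.

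By Lemma \ref{probe}(1), each perturbation is uniformly bounded in $L^\infty$. The Weitzenb\"ock formula has a positive quartic term, so Moser iteration bounds $\|\Phi\|_\infty$ for solutions. This bounds $\|F_A^+\|_\infty$ and the energy. Uhlenbeck compactness therefore applies, in the form used for holonomy perturbations in \cite[Section 3]{Kr}. A sequence of solutions at level zero has a subsequence converging, away from at most $\ell$ points, to a pair at some level $\ell$. By Lemma \ref{probe}(2), the limit solves the same perturbed equations. We forget the positions of the bubbles and regard the union of the moduli spaces at all levels as a compact space. The same holds for compact families of perturbations.

\subsection{Counting ends}
Take surfaces representing sufficiently divisible classes $h_1,\dots,h_\delta$, with neighborhoods no three of which meet. Let $\mathcal V_i$ be the usual codimension two representative of $\mu(h_i)$, defined by restriction to the $i$th neighborhood \cite{DK}. By the Sard--Smale theorem, we can arrange the following at all levels.
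\begin{itemize}
\item The free solutions form oriented manifolds of the expected dimension.
\item They restrict irreducibly to each neighborhood, since reducibility there has infinite codimension.
\item All intersections of the $\mathcal V_i$ with the free solutions and the instantons are transverse.
\item The abelian solutions form finitely many regular compact moduli spaces $M_\s$, which compute $\SW(\s)$.
\end{itemize}

Let $N$ be the $1$-manifold of free solutions at level zero that lie in every $\mathcal V_i$. A non-abelian limit point at level $\ell$ lies in at least $\delta-2\ell$ of the $\mathcal V_i$. Such free solutions have dimension at most $1-2\ell$, and such instantons have negative dimension. Hence $N\cup\bigcup_\s M_\s$ is compact.

We use Borel--Moore homology with rational coefficients. The boundary of $[N]$ lies in $\bigoplus_\s H_0(M_\s)$. Let $n(\s)$ be the degree of its component in $M_\s$. Then
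\begin{equation}\label{total}
\sum_\s n(\s)=0.
\end{equation}

\begin{lemma}\label{vanish}
If $\SW(\s)=0$, then $n(\s)=0$.
\end{lemma}
\begin{proof}
The space $\mathcal B$ of abelian pairs of type $\s$ is homotopy equivalent to $\mathbb{CP}^\infty$. So $M_\s$ bounds a compact rational chain in $\mathcal B$. By Lemma \ref{probe}(3), there are probes $s_1,\dots,s_k$ with no common zero on $X$ throughout a neighborhood $\mathcal O$ of this chain. For $\eta=(\omega,\psi_1,\dots,\psi_k)$ of class $L^q$, consider the additional perturbation
$$(1+\|\Phi\|_2^2)^{-3}\Big(\omega\otimes\sum_a i(s_as_a^*)_0,\ \sum_a\psi_a\otimes s_a\Big).$$
At each point of $\mathcal O$, it is surjective as a function of $\eta$ onto the abelian part of the target. Thus the space of pairs $(x,\eta)$, with $x\in\mathcal O$ solving the equations for $\eta$, is an affine bundle over $\mathcal O$. In particular, $M_\s\times\{0\}$ bounds a chain in this space.

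The projection to $\eta$ is Fredholm. Choose a finite-dimensional space $H$ of smooth parameters which is transverse to the projection along the chain and passes sufficiently close to all of its image. The implicit function theorem moves the chain, relative to its boundary, into the preimage of $H$. We obtain an oriented manifold $U$, open in the space of abelian solutions over $H$, in which $M_\s$ is null-homologous. Moreover, $M_\s$ is the regular fiber of $U\to H$ over $0$.

Now consider the full equations over $H$, and write $\pi$ for the projection to $H$. Add $|\eta|^2$ times a generic element of $\mathcal P_0$. This changes neither $U$ nor the equations at $\eta=0$, and it gives the transversality properties above for free solutions in the family. Let $b=\dim H$. The cut-down free solutions at level zero form an oriented $(b+1)$-manifold $N_H$. Its free limit points at positive levels lie in manifolds of dimension at most $b-1$. So $[N_H]$ extends to a Borel--Moore class on the union of $N_H$ with these points. Adjoining $U$ to this union gives a locally compact space in which $U$ is closed. The boundary map then yields a class $\gamma\in H_b^{BM}(U)$.

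Let $u$ generate $H^b(H,H\setminus0)$. Cap product with $\pi^*u$ commutes with the boundary map up to sign, and it takes the extended class to $[N]$. Therefore $n(\s)$ is, up to sign, the degree of $\pi^*u\cap\gamma$. This is the intersection number of $\gamma$ with $M_\s$ in $U$. It is zero because $M_\s$ is null-homologous in $U$.
\end{proof}

\begin{mainB}
If $p$ has degree at most $c(X)-3$ and takes integer values on the basic classes, then $\sum_\s\SW(\s)\,p(K_\s)$ is even.
\end{mainB}
\begin{proof}
For a basic class, $M_\s$ is a finite set at level zero, and we compute $n(\s)$ as in \cite{FL2}. Near $x\in M_\s$, the moduli space is the quotient by $U(1)$ of the zero set of an equivariant map $\mathbb C^{k+\delta+1}\to\mathbb C^k$, where all weights are one. Its link is thus homologous to $\pm\mathbb{CP}^\delta$ in $\mathbb{CP}^{k+\delta}$. On this link, $\mu(h)$ is $\frac12(K_\s-\Lambda)\cdot h$ times a generator of $H^2$. So \eqref{total} and Lemma \ref{vanish} give
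$$\sum_{\s\text{ basic}}\ \sum_{x\in M_\s}\epsilon_x\prod_{i=1}^{\delta}(K_\s-\Lambda)\cdot h_i=0,$$
with signs $\epsilon_x$ independent of the $h_i$. Since $(K_\s-\Lambda)\cdot\Lambda$ is a nonzero constant, $p$ agrees on the basic classes with a homogeneous polynomial of degree $\delta$ in $K_\s-\Lambda$. Hence $\sum\epsilon_x\,p(K_\s)=0$. Reducing mod $2$ gives the result.
\end{proof}

\section{Two handlebodies}\label{sec:handles}

Given knots $J_1,\dots,J_n$, choose points $p_i\in\partial B^3$ and tie $J_i$ into the circle $S^1\times\{p_i\}$. Let $V(J_1,\dots,J_n)$ be the result of attaching $0$-framed $2$-handles to $S^1\times B^3$ along these circles. It is simply connected and has zero intersection form. Its second homology is generated by the differences $u_i-u_j$ of the cores. Its boundary has first homology $\Z^{n-1}$, and so has a unique torsion spin$^c$ structure $\s_0$.

Write $V_n=V(T,\dots,T)$, and let $\mu\subset\partial V_n$ be a further circle $S^1\times\{pt\}$. A $0$-framed handle along $\mu$ cancels the $1$-handle and produces $\natural^nX_0(T)$.

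Suppose $J'$ is obtained from $J$ by changing a positive crossing. Attaching a $(-1)$-framed handle along the crossing circle gives an embedding
\begin{equation}\label{cross}
V(J,\dots)\subset V(J',\dots)\#\CPb .
\end{equation}
The crossing circle bounds a genus one surface in the complement of $J$. Hence the exceptional class is represented by a torus outside $V(J,\dots)$. The same construction for traces embeds $X_0(T)$ in $\CPb$, so we have embeddings
\begin{equation}\label{defin}
V_n\subset\natural^nX_0(T)\subset\#^n\CPb,
\end{equation}
the second of which is zero on $H_2$.

\subsection{The branched cover}
Take $n=4$, with indices in $\Z/4$. Place the $p_i$ on the equator so that a quarter rotation $\theta$ of $B^3$ permutes them. Then $\theta$ acts on $V(J,J,J,J)$.

\begin{lemma}\label{trace}
There is a $\theta$-invariant handlebody $W(J)\subset V(J,J,J,J)\#^4\CPb$, with one $0$-handle and four $2$-handles, which has the following properties.
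\begin{enumerate}
\item The $2$-handles represent $\Gamma_i=u_i-u_{i+1}-S_i$, where the $S_i$ are the exceptional classes. In particular, $\Gamma_i\cdot\Gamma_j=-\delta_{ij}$.
\item The boundary is the four-fold cyclic branched cover of $\Wh^-(J)$, and $\theta$ generates the deck group.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $S^1=I\cup I'$, with the knots tied over $I$, and take $I\times B^3$ as the $0$-handle. Let $\gamma_i$ be the equatorial arc from $p_i$ to $p_{i+1}$, slightly shortened. Let $L_i$ be the boundary of the rectangle $I\times\gamma_i$, with its two long sides carried through the knots as $0$-framed parallels. The $L_i$ bound disjoint $0$-framed disks outside the $0$-handle, each consisting of $I'\times\gamma_i$ and two parallel cores. Blow up one point on each disk, equivariantly, and let $W(J)$ be the resulting trace. This gives (1).

In the quotient of $\partial(I\times B^3)$ by $\theta$, the $L_i$ become a single curve $L$, and the axis becomes an unknot $O$. Before $J$ is tied in, let $A$ be a small circle around the two long sides of $L$. Then $O\cup L\cup A$ is the Borromean rings, and tying in $J$ is infection along $A$. Surgery on $L$ with coefficient $-1$ puts a right-handed full twist on two oppositely oriented strands of $O$. This creates a negative clasp, and turns $O$ into $\Wh^-(J)$. The framing $-1$ lifts to the framing $-1$ on each $L_i$, which proves (2).
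\end{proof}

\subsection{Floer homology}
We grade $HF^-$ so that the top generator for $S^3$ has degree zero, and we work in the torsion spin$^c$ structure. For a null-homologous knot $\kappa\subset Y$, let $A_j(\kappa)$ be the subcomplex of $CFK^\infty$ on which the two filtrations are at most $0$ and $j$. The integer surgery triangle and the large surgery formula \cite{OS03,OS04} give an exact sequence
\begin{equation}\label{les}
\cdots\to H_d(A_0(\kappa))\to HF^-_d(Y)\to HF^-_{d-1/2}(Y_0(\kappa))\to H_{d-1}(A_0(\kappa))\to\cdots,
\end{equation}
where the middle map is induced by the $2$-handle.

\begin{lemma}\label{floer}
The group $HF^-(\partial V_n,\s_0)$ vanishes above degree $d_n=(1-n)/2$. In degree $d_n$, it has dimension one and is spanned by $F_{V_n}(1)$.
\end{lemma}
\begin{proof}
First observe that $F_{V_n}(1)$ and its image under the handle along $\mu$ are both nonzero. Indeed, by \eqref{defin} they map to a power of $U$ under the remainder of a negative-definite cobordism from $S^3$ to itself.

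We use induction on $n$, starting from $V_1=B^4$. The module $HF^-(S^3_0(T))$ is free on generators of degrees $-1/2$ and $-3/2$ \cite{OS03}. Zero surgery on $\mu\subset\partial V_n$ gives $\#^nS^3_0(T)$, whose $HF^-$ therefore vanishes above degree $d_n-1/2$. By induction and the observation above, the middle map of \eqref{les} for $\mu$ is injective when $d\ge d_n$. It follows that the homology of $A_0(\mu)$ lies in degrees at most $d_n-1$. Since $\mu$ bounds a genus one surface, the homologies of $A_1(\mu)$ and $A_{-1}(\mu)$ are $HF^-(\partial V_n)$ and its shift down by $2$.

Now $\partial V_{n+1}$ is zero surgery on $\mu\#T$. The complex of $T$ has three generators, with Alexander and Maslov gradings $(1,0)$, $(0,-1)$ and $(-1,-2)$. So $A_0(\mu\#T)$ has a filtration whose quotients are $A_{-1}(\mu)$, $A_0(\mu)$ shifted down by $1$, and $A_1(\mu)$ shifted down by $2$. Each has homology in degrees at most $d_n-2$. By \eqref{les}, the map $HF^-_d(\partial V_n)\to HF^-_{d-1/2}(\partial V_{n+1})$ is onto for $d\ge d_n$. This completes the induction.
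\end{proof}

\section{Basic classes}\label{sec:basic}

In this section, we suppose that Theorem \ref{main} fails for $J_1,\dots,J_m$, and we construct a closed manifold. Doubling preserves concordance, so we may assume that each $J_k$ can be turned into $T$ by changing positive crossings. Put $n=4m$.

\subsection{An embedding}
The facts about elliptic surfaces used below can be found in \cite{GS}. Take a fibration of $E(1)$ with a cusp fiber $F'$ and ten nodal fibers, and blow down a section. A regular fiber $F$ and the cusp $F'$ now have square one and meet once. Blow up a point of $F$ and a point of $F'$, away from their intersection, and call the exceptional spheres $x$ and $R$. The result is $E(1)\#\CPb$, with fiber $F$ and section $x$, and $F'$ has square zero.

Let $Q$ be the exterior of $F$, with boundary $F\times S^1_\mu$. The punctured cusp $F'$ is the spine of a $0$-framed $2$-handle attached along $\mu$ with $T$ tied in. It meets $R$ once. Away from this handle, $Q$ contains the following:
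\begin{itemize}
\item the punctured sphere $x$, which is a $(-1)$-framed disk bounded by $\mu$;
\item $(-1)$-framed vanishing disks for a basis $\nu,\beta$ of $H_1(F)$;
\item an $E_8$ plumbing of $(-2)$-spheres.
\end{itemize}

Let $P$ be a sphere with $n$ holes, arranged in $m$ disjoint round disks $D_k$ with four symmetrically placed holes in each. We index the holes by $\alpha=(k,i)$ with $i\in\Z/4$, write $\alpha+1=(k,i+1)$, and refer to the four indices with a given $k$ as a \emph{block}. Glue a copy $Q_\alpha$ of $Q$ to each boundary component of $S^1_\mu\times S^1_\nu\times P$, sending $\beta$ to the boundary circle $\partial_\alpha$ of $P$. Every orientation-preserving diffeomorphism of $T^3$ extends over the exterior of a fiber in $E(1)$. So the result is
$$X_1\cong E(n)\#^n\CPb,$$
with fiber $f=S^1_\mu\times S^1_\nu$ and exceptional spheres $R_\alpha$. Its basic classes are $jf+\sum\pm R_\alpha$, with $j$ even and $|j|\le n-2$. Those with $j=n-2$ have invariant $\pm1$.

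Join the center of $D_k$ to its four holes by radial arcs. A neighborhood of this tree in $S^1_\nu\times P$ is a $3$-ball. Its product with $S^1_\mu$, together with the four cusp handles, is a copy of $V_4$. Blow up inside it as in \eqref{cross} and Lemma \ref{trace}, so that it contains $W(J_k)$. Let $X$ be the result of doing this in every block. Denote the new exceptional classes by $E_1,\dots,E_a$ for the crossing changes and by $S_\alpha$ for Lemma \ref{trace}. Connect the pieces by $1$-handles to get
$$V=\natural^mV_4\subset X_1,\qquad W=\natural_kW(J_k)\subset V\#^{a+n}\CPb\subset X.$$

We will use the following surfaces, all of which lie outside $W$. Put $F_\alpha=\nu\times\partial_\alpha$, oriented so that $F_\alpha\cdot u_\alpha=R_\alpha\cdot u_\alpha=1$.
\begin{enumerate}
\item[(a)] The square zero tori $f$, $G_\alpha=\mu\times\partial_\alpha$, and $\nu\times\partial D_k$. The last represents the sum of the $F_\alpha$ in a block.
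\item[(b)] For an arc $\gamma$ joining two holes, the $(-2)$-sphere $\rho_\gamma$ obtained by capping $\mu\times\gamma$ with two disks $x$. We place it and the $G_\alpha$ at $\nu$-levels away from $V$.
\item[(c)] For such an arc missing the trees, the $(-2)$-sphere $\rho'_\gamma$ obtained by capping $\nu\times\gamma$ with vanishing disks. It meets $G_\alpha$ once if $\gamma$ ends at $\alpha$.
\item[(d)] The $E_8$ plumbings, and the $(-n)$-sphere $z$ obtained by capping $P$ with vanishing disks. We have $z\cdot f=1$.
\item[(e)] Tori of square $-1$ representing $E_l$ and $F_\alpha-R_\alpha$. The latter is obtained by tubing along the core $u_\alpha$.
\item[(f)] For $i\ne i'$, a torus of square $-2$ representing $F_{k,i+1}+\dots+F_{k,i'}+S_{k,i}-S_{k,i'}$. To construct it, multiply $\nu$ by a curve around these holes that crosses only $\gamma_i$ and $\gamma_{i'}$, once each. Then tube to the two exceptional spheres along the disks of Lemma \ref{trace}.
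\item[(g)] Spheres of square $-3$ representing $\Delta_\alpha=R_\alpha-S_\alpha+S_{\alpha-1}$, obtained by tubing in the same way.
\end{enumerate}
The surfaces in (a)--(d) and the tori $F_\alpha-R_\alpha$ lie outside $V$.

Rotating each $D_k$ by a quarter turn, and cutting off outside $D_k$, defines a diffeomorphism $\theta$ of $X$. It preserves $f$, permutes the $E_l$, and shifts the indices $\alpha$. The complement of the $W(J_k)$ is simply connected, because the $S_\alpha$ kill the meridians of the $2$-handles. It also contains spheres of odd square, and moving an arc across one of these changes its framing. We may therefore isotope $\theta$, relative to the $W(J_k)$, so that it acts by a quarter rotation on the connecting $1$-handles. Then $\partial W$ is the four-fold branched cover of $\#_k\Wh^-(J_k)$, with deck transformation $\theta$.

\subsection{Replacing the handlebody}
Let $B$ be the four-fold cyclic branched cover of the assumed slice disk. It is a $\Z/2$-homology ball \cite{CaG}. Define
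$$X_B=(X\setminus\operatorname{int}W)\cup B .$$
The diffeomorphism $\theta$ extends over $B$ by the deck transformation. Since $\partial W$ is a homology sphere, $H_1(X_B)=H_1(B)$ has odd order, and the intersection lattice of $X_B$ is the orthogonal complement of the $\Gamma_\alpha$ in $H_2(X)$. We compute
\begin{equation}\label{numbers}
\chi_h(X_B)=n,\qquad (2\chi+3\sigma)(X_B)=-n-a,\qquad c(X_B)=2n+a .
\end{equation}

We recall three facts about a closed manifold with $b_1=0$ and $b^+>1$, a basic class $K=K_\s$, and a connected embedded surface $\Sigma$ of genus $g$.
\begin{enumerate}
\item[(i)] If $g>0$ and $\Sigma^2\ge0$, then $|K\cdot\Sigma|+\Sigma^2+2\dim M_\s\le2g-2$ \cite{OShigher}.
\item[(ii)] If $g>0$ and the manifold has simple type, then $|K\cdot\Sigma|+\Sigma^2\le2g-2$ \cite{OSthom}.
\item[(iii)] If $g=0$ and $K\cdot\Sigma\ge-\Sigma^2>0$, then $\SW(\s+\Sigma)=\pm\SW(\s)$ \cite{FS}. For simple type, it follows that $|K\cdot\Sigma|\le-\Sigma^2$ for every sphere of negative square.
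\end{enumerate}

\begin{proposition}\label{classes}
The manifold $X_B$ has simple type. Each of its basic classes is the orthogonal projection of a class
$$\widetilde K=jf+\sum r_\alpha R_\alpha+\sum s_\alpha S_\alpha+\sum e_lE_l,$$
where $j$ is even, $|j|\le n-2$, and all of the numbers
$$r_\alpha,\qquad s_\alpha,\qquad e_l,\qquad c_\alpha=s_\alpha+r_\alpha-r_{\alpha+1}$$
are $\pm1$. The coefficients are determined by the basic class, except that the two constant values of $s$ on a block give the same projection.
\end{proposition}
\begin{proof}
Resolving the union of $\rho'_\gamma$ with two parallel copies of $G_\alpha$ gives a genus two surface of square $2$. By (i), $X_B$ has simple type.

Let $K$ be a basic class. By (ii), it vanishes on the tori in (a). It vanishes on $\rho'_\gamma$ as well, since $\rho'_\gamma+G_\alpha$ is a square zero torus for suitable orientations.

Sliding $\gamma$ across a third hole $\alpha$ changes $\rho_\gamma$ by $\pm G_\alpha$. The reflections in these two spheres are realized by diffeomorphisms, and their product changes $K$ by $\pm(K\cdot\rho_\gamma)G_\alpha$. There are finitely many basic classes, so $K\cdot\rho_\gamma=0$.

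On an $E_8$ plumbing, $K$ is twice a lattice vector. Every root is represented by a sphere, and a nonzero lattice vector has pairing at least $2$ with some root. So (iii) shows that $K$ vanishes on $E_8$.

Lift $K$ to a characteristic class $\widetilde K$ on $X$. The lift is unique up to even multiples of the $\Gamma_\alpha$. Since $K$ vanishes on the sum of the $F_\alpha$ in each block, we can arrange that $\widetilde K\cdot F_\alpha=0$ for all $\alpha$. The remaining freedom is to add an even multiple of $\sum_i\Gamma_{k,i}=-\sum_iS_{k,i}$ in each block.

The classes $f$, $F_\alpha$, $G_\alpha$, $\rho_\gamma$, $\rho'_\gamma$ and the $E_8$ lattices span $f^\perp\subset H_2(E(n);\Q)$. Indeed, the $F_\alpha$ and $G_\alpha$ span an isotropic subspace of rank $2(n-1)$, dual to the spheres in (b) and (c), and this gives total rank $12n-3$. Hence the component of $\widetilde K$ in $H_2(E(n))$ is $jf$, with $j=K\cdot z$ even. By (iii), $|j|\le n$. Equality would make one of $K\pm2z$ a basic class that is nonzero on $f$, so $|j|\le n-2$.

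The tori in (e) give $r_\alpha,e_l=\pm1$. Those in (f) show that the $s_\alpha$ in a block differ by at most $2$, so we may take $s_\alpha=\pm1$. Finally, $c_\alpha=\widetilde K\cdot\Gamma_\alpha$ is odd, and
$$-n-a=K^2=\widetilde K^2+\sum c_\alpha^2=-2n-a+\sum c_\alpha^2 .$$
Thus every $c_\alpha$ is $\pm1$.
\end{proof}

\section{The parity argument}\label{sec:proof}

We keep the notation of Section \ref{sec:basic}. Consider the basic spin$^c$ structures on $X_B$ with $j=n-2$, all $e_l=1$, and $r_\alpha=1$ outside the first block. Let $w(r,s)\in\Z/2$ be the sum of their invariants, taken over those with values $r=(r_1,\dots,r_4)$ and $s=(s_1,\dots,s_4)$ on the first block.

When $r={+}{+}{+}{+}$, we have $s=c$. Write $\lambda(c)=w({+}{+}{+}{+},c)$ for nonconstant $c\in\{\pm1\}^4$. Write $\lambda_0$ for the single value corresponding to constant $c$. Because of the diffeomorphism $\theta$, the function $\lambda$ is invariant under cyclic rotation.

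\begin{lemma}\label{depends}
If $r,s\in\{\pm1\}^4$ and $c_i=s_i+r_i-r_{i+1}$ defines a nonconstant element of $\{\pm1\}^4$, then $w(r,s)=\lambda(c)$.
\end{lemma}
\begin{proof}
Fix $c$. A vector $r$ gives an admissible $s$ exactly when $r_i\ge r_{i+1}$ for $c_i=1$ and $r_i\le r_{i+1}$ for $c_i=-1$. Since $c$ is nonconstant, these inequalities define a partial order on the four indices. So any admissible $r$ can be changed to ${+}{+}{+}{+}$ through admissible vectors, one entry at a time.

Changing $r_i$ from $-1$ to $1$ changes $(s_i,s_{i-1})$ from $(1,-1)$ to $(-1,1)$. Before the change $K\cdot\Delta_i=3$, and the change replaces $K$ by $K+2\Delta_i$. By (iii), applied in both directions, it preserves $w$.
\end{proof}

\begin{lemma}\label{odd}
We have $\lambda_0=1$.
\end{lemma}
\begin{proof}
Every rotation orbit of nonconstant vectors has even size. So it suffices to show that $\lambda_0+\sum_c\lambda(c)=1$.

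Let $Z$ be the exterior of $V$ in $X_1$, and write $X_B=V_B\cup Z$. Thus $V_B$ is obtained from $V\#^{a+n}\CPb$ by replacing $W$ with $B$. We have $b^+(Z)=5m-1$. The tori $F_\alpha$ show that $H_2(X_1)\to H_2(V,\partial V)$ is onto, so $H_1(Z)=0$. Let $\mathfrak t$ be the restriction to $Z$ of the class $(n-2)f+\sum R_\alpha$.

Rationally, the intersection form of $V_B$ is the sum of the zero form of $V$ and the lattice spanned by the $E_l$. Let $\mathcal S$ be the set of spin$^c$ structures on $V_B$ with rational Chern class $\sum E_l$. It has $|H_1(B)|$ elements, which is an odd number. The sum that we want is the sum of $\SW$ over all spin$^c$ structures that restrict to $\mathfrak t$ and to an element of $\mathcal S$. By the gluing theorem \cite[Proposition 27.4.1]{KM}, it equals
$$\sum_{\s\in\mathcal S}\big\langle\psi(V_B,\s),\varphi(Z,\mathfrak t)\big\rangle,$$
where $\psi(V_B,\s)\in\widehat{HM}(\partial V,\s_0)$ and $\varphi(Z,\mathfrak t)$ are the relative invariants. The same theorem applied to $X_1$ gives $\langle\psi(V),\varphi(Z,\mathfrak t)\rangle=1$, where $V$ carries its torsion spin$^c$ structure.

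The grading formula puts every $\psi(V_B,\s)$ in the same degree as $\psi(V)$. The Floer group has dimension one in this degree. This follows from Lemma \ref{floer}, the K\"unneth formula, and the isomorphism of $\widehat{HM}$ with $HF^-$ as absolutely graded groups \cite{KLT,CG,Ra}.

It remains to show that $\psi(V_B,\s)\ne0$. By \eqref{defin}, $V$ embeds in a connected sum of copies of $\CPb$ by a map that is zero on $H_2$. Let $C$ be the complement. Then $V_B\cup C$ is negative definite with $b_1=0$. The restriction $H^1(C)\to H^1(\partial V)$ is onto, so $\s$ glues in a unique way to a spin$^c$ structure on $C$ extending $\s_0$. The resulting closed manifold induces a power of $U$ on $\widehat{HM}(S^3)$ \cite[Proposition 39.1.2]{KM}. This map factors through $\psi(V_B,\s)$, which is therefore nonzero. Hence $\psi(V_B,\s)=\psi(V)$ for every $\s\in\mathcal S$, and the sum is odd.
\end{proof}

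\begin{mainA}
If $J_1,\dots,J_m\ge T$, then $\#_k\Wh^-(J_k)$ is not smoothly slice in any $\Z/2$-homology ball.
\end{mainA}
\begin{proof}
Suppose otherwise, and form $X_B$. Choose $\gamma$ and $\alpha$ with $\rho'_\gamma\cdot G_\alpha=1$, and put $\Lambda=\rho'_\gamma-(2n-3)G_\alpha$. Then $\Lambda^2=4-4n$, and $\Lambda$ is orthogonal to every basic class. It is also orthogonal to the $(-3)$-spheres $\Delta_\alpha$. So Theorem \ref{sumrule} applies.

The numbers $j$, $e_l$, $r_\alpha$ and $s_1-s_3$ are linear functions of a basic class, given by the surfaces in (d), (e) and (f). Write $\hat y=(1+y)/2$, and set
$$L=\hat r_3+\hat r_4-1+\frac{s_1-s_3}{2},\qquad
p=\binom{(j+n-2)/2}{n-2}\cdot\prod_l\hat e_l\cdot\prod_{\alpha\notin\text{first block}}\hat r_\alpha\cdot\hat r_1\hat r_2\,L .$$
The polynomial $p$ takes integer values on the basic classes. Its degree is $(n-2)+a+(n-4)+3$, which equals $c(X_B)-3$ by \eqref{numbers}. Theorem \ref{sumrule} therefore says that the sum of $w(r,s)$, over the pairs with $r_1=r_2=1$ and $L$ odd, is zero.

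We list these pairs by their values of $c$. Recall that $r_i\ne r_{i+1}$ forces $c_i=r_i=-s_i$, and that $c_i=s_i$ otherwise.
\begin{center}
\begin{tabular}{|c|c|l|}
\hline
$r$ & $L$ is odd when & values of $c$\\
\hline
${+}{+}{+}{+}$ & $c_1=c_3$ & constant, ${+}{+}{+}{-}$, ${+}{-}{+}{+}$, ${+}{-}{+}{-}$,\\
 & & ${-}{+}{-}{+}$, ${-}{+}{-}{-}$, ${-}{-}{-}{+}$\\
\hline
${+}{+}{+}{-}$ & $c_1=1$ & ${+}{+}{+}{-}$, ${+}{-}{+}{-}$\\
\hline
${+}{+}{-}{+}$ & $c_1=-1$ & ${-}{+}{-}{+}$, ${-}{+}{-}{-}$\\
\hline
${+}{+}{-}{-}$ & $c_1=c_3$ & ${+}{+}{+}{-}$, ${-}{+}{-}{-}$\\
\hline
\end{tabular}
\end{center}
By Lemma \ref{depends}, the relation becomes
$$\lambda_0+\lambda({+}{+}{+}{-})+\lambda({+}{-}{+}{+})+\lambda({-}{+}{-}{-})+\lambda({-}{-}{-}{+})=0 .$$
The last four terms cancel in pairs by rotation invariance. Thus $\lambda_0=0$, which contradicts Lemma \ref{odd}.
\end{proof}

\end{document}
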